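\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Mod}{\mathcal M}
\newcommand{\tp}{\mathsf T}

\title[Moduli spaces of Yamabe metrics]{On the Moduli Space of Yamabe Metrics\\ in a Conformal Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the topological spaces that occur as the set of isometry classes of Yamabe minimizers in a conformal class on a closed manifold.
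They are exactly the nonempty compact polyhedra.
Before isometric minimizers are identified, every nonempty compact real algebraic set occurs.
We also construct, in each dimension $N\ge3$, a conformal class with a continuum of pairwise non-isometric minimizers.
The main construction starts from a variational problem on a sphere of matrices whose minimizers form a projective space.
A nonnegative change of the inverse metric selects any prescribed intersection of quadrics, and a warped torus factor corrects the scalar curvature exactly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}
Let $(M^N,g)$ be a smooth closed connected Riemannian manifold, $N\ge3$.
A \emph{Yamabe metric} is a minimizer of the total scalar curvature among the unit-volume metrics conformal to $g$.
Such metrics exist by the work of Yamabe~\cite{Yamabe}, Trudinger~\cite{Trudinger}, Aubin~\cite{Aubin}, and Schoen~\cite{Schoen84}.
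We ask how far they can be from unique: are there only finitely many up to isometry, and if not, what spaces can they form?

Put $c_N:=(N-2)/(4(N-1))$, $p:=2N/(N-2)$, and $L_g:=-\Delta_g+c_NR_g$.
We normalize the energy and the Yamabe constant by
\[
 E_g(u):=\int_M\bigl(|\nabla u|_g^2+c_NR_gu^2\bigr)\dd v_g,\qquad
 Y=Y(M,[g]):=\inf_{u\ne0}\frac{E_g(u)}{\|u\|_p^2}.
\]
The Yamabe metrics are then the metrics $u^{4/(N-2)}g$ with
\begin{equation}\label{eq:PDE}
 L_gu=Yu^{p-1},\qquad u>0,\qquad \int_Mu^p\dd v_g=1.
\end{equation}
Let $\Y(M,[g])$ be their set, with the $C^\infty$ topology.
An isometry between two of them is a conformal diffeomorphism.
Hence the \emph{moduli space}
\[
 \Mod(M,[g]):=\Y(M,[g])/\Conf(M,[g])
\]
is the set of their isometry classes.

If $Y\le0$, the maximum principle shows that $\Y$ is a point.
Obata~\cite{Obata} proved that $\Mod$ is a point whenever $[g]$ contains an Einstein metric.
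Anderson~\cite{Anderson} showed that the Yamabe metric is unique for an open dense set of positive conformal classes.
On a long product $S^1\times S^{N-1}$, Kobayashi~\cite{Kobayashi} and Schoen~\cite{Schoen89} found a circle of Yamabe metrics.
These are translates of one another, so $\Mod$ is again a point.

More is known about multiplicity when nonminimizing solutions are admitted.
Pollack~\cite{Pollack} obtained arbitrarily many constant scalar curvature metrics by gluing, and Bettiol--Piccione~\cite{BP} obtained multiple solutions by bifurcation on collapsing submersions.
For $N\le24$, Khuri--Marques--Schoen~\cite{KMS} used the positive mass theorem to prove compactness of the full solution set off the round sphere, and finiteness for generic classes.
For $N\ge25$, Brendle~\cite{Brendle} and Brendle--Marques~\cite{BM} constructed sequences of solutions that blow up.

For minimizers, compactness holds off the round sphere in all dimensions.
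Carlotto--Chodosh--Rubinstein~\cite{CCR} and Engelstein--Neumayer--Spolaor~\cite{ENS} used the analyticity of the reduced Yamabe functional to study the flow and the energy near possibly degenerate solutions.
These results do not decide whether $\Mod$ is finite.
In the examples known to us, every connected family of Yamabe metrics in a conformal class lies in one orbit of the conformal group.
We show that, topologically, there is no restriction on $\Mod$ beyond the one imposed by compactness and analyticity.
A \emph{compact polyhedron} means a space homeomorphic to a finite simplicial complex.

\begin{maintheorem}\label{thm:main}
A topological space is homeomorphic to $\Mod(M,[g])$ for some closed connected $(M,g)$ of dimension at least three if and only if it is a nonempty compact polyhedron.
Each such polyhedron occurs in all sufficiently large dimensions.
\end{maintheorem}

\begin{maincorollary}\label{cor:main}
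Every closed smooth manifold is homeomorphic to the moduli space of Yamabe metrics of some conformal class.
Every finitely presented group is the fundamental group of such a moduli space.
\end{maincorollary}

The set of minimizers is equally flexible before the quotient is taken.
In particular, it need not be a manifold.

\begin{maintheorem}\label{thm:algebraic}
Let $A\subset\R^s$ be a nonempty compact real algebraic set.
In every sufficiently large dimension, there is a closed connected $(M,g)$ with $\Y(M,[g])$ homeomorphic to $A$.
\end{maintheorem}

The dimension in these two theorems depends on the prescribed space; an explicit bound is \eqref{eq:dimension}.
We do not determine which polyhedra occur in a fixed dimension.
Finiteness, however, fails in all dimensions, including those covered by~\cite{KMS}.

\begin{maintheorem}\label{thm:continuum}
For every $N\ge3$, the manifold $S^1\times S^2\times T^{N-3}$ has a conformal class containing a continuum of pairwise non-isometric Yamabe metrics.
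\end{maintheorem}

Theorems~\ref{thm:main} and~\ref{thm:algebraic} are universality statements of the kind proved by Mn\"ev~\cite{Mnev} for configuration spaces and by Vakil~\cite{Vakil} for moduli spaces in algebraic geometry.

\medskip
\noindent\textsc{The selection of minimizers.}
Consider a variational problem whose minimizers $U_z$ are known.
Add $\int h(\mathrm du,\mathrm du)$ to its energy, where $h$ is a nonnegative symmetric tensor, and keep the measure and the potential fixed.
The new minimizers are the $U_z$ with $h(\mathrm dU_z,\mathrm dU_z)\equiv0$, as long as there is one.
No smallness or nondegeneracy is needed.

For this to be useful, the differentials $\mathrm dU_z$ must satisfy few linear relations at a point.
We obtain such a family on the unit sphere of $k\times k$ matrices.
Proposition~\ref{prop:model} shows that the right-invariant minimizers of a subcritical problem there are exactly
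\[
 U_z(X)=U(z^\tp XX^\tp z),\qquad z\in\RP^{k-1}.
\]
The differential of $U_z$ is a multiple of a covector that depends linearly on $zz^\tp$.
Linear conditions on it are therefore quadratic equations in $z$, and every projective variety can be defined by quadrics after a Veronese embedding.
The proof of the proposition adapts the concentration analysis of Ni--Takagi~\cite{NT} and the usual local uniqueness argument for peaks, for which see Grossi~\cite{Grossi}.

\medskip
\noindent\textsc{The passage to the Yamabe equation.}
A subcritical equation on the base of a fibration with minimal fibers can be read as the Yamabe equation on the total space; see Akutagawa--Florit--Petean~\cite{AFP} for products and Otoba--Petean~\cite{OP} for harmonic submersions.
When the fibers are small, minimizers are constant along them, as in the work of Terracini--Tzvetkov--Visciglia~\cite{TTV} on ground states.
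Our change of the base metric alters both the volume form and the scalar curvature.
We restore the first with one warped circle.
We restore the second with further circles, whose logarithmic lengths are the coordinates of a Nash embedding.
Auxiliary circle factors and Nash's theorem were used by Tao~\cite{TaoWell,TaoEuler} to prove universality results for evolution equations.

\medskip
\noindent\textsc{Organization.}
Section~\ref{sec:preliminaries} states the results we quote and proves an averaging lemma.
Section~\ref{sec:continuum} proves Theorem~\ref{thm:continuum}.
Section~\ref{sec:model} solves the model problem, and Section~\ref{sec:realization} converts it into a Yamabe problem with prescribed minimizers.
Section~\ref{sec:proofs} proves Theorems~\ref{thm:main} and~\ref{thm:algebraic}.

\medskip
\noindent\textsc{Statement on the Use of AI.}
This paper was written by an AI system.
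No computer calculation enters the proofs.

\section{Preliminaries}\label{sec:preliminaries}
We identify a Yamabe metric with the corresponding solution of \eqref{eq:PDE}.
Points of $\RP^{k-1}$ are represented by unit vectors, and their distance is the angle between the lines they span.

\subsection{Yamabe metrics and the Sobolev inequality}
In the next theorem, the first assertion is due to Obata~\cite{Obata}.
Compactness of $\Y$ follows from the strict inequality of Aubin and Schoen; see \cite{LP,Anderson}.
Compactness of the conformal group is the theorem of Ferrand and Obata; see \cite{Schoen95}.

\begin{theorem}\label{thm:standard}
If $(M,g)$ is conformally diffeomorphic to the round sphere, then $\Mod(M,[g])$ is a point.
Otherwise, $\Y(M,[g])$ is nonempty and compact, and $\Conf(M,[g])$ is a compact Lie group.
\end{theorem}

On a closed $N$-manifold, we have
\begin{equation}\label{eq:Sobolev}
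 \|v\|_p^2\le C\bigl(\|\nabla v\|_2^2+\|v\|_2^2\bigr),
\end{equation}
where $C$ depends only on $N$, a bound for the curvature, and a lower bound for the injectivity radius; see \cite[Chapter~3]{Hebey}.

\subsection{The Euclidean ground state}
Part (i) below is due to Gidas--Spruck~\cite{GS}, and part (ii) to Gidas--Ni--Nirenberg~\cite{GNN} and Kwong~\cite{Kwong}.
For part (iii), see \cite{Kwong,NT}; a bounded solution of the linearized equation decays exponentially and so belongs to $H^1$.

\begin{lemma}[Classification and nondegeneracy]\label{lem:ground}
Let $d\ge3$ and $2<p<2d/(d-2)$.
\begin{enumerate}
\item[(i)] The equation $-\Delta v=v^{p-1}$ has no positive solution on $\R^d$.
\item[(ii)] The positive solutions of $-\Delta v+v=v^{p-1}$ on $\R^d$ that tend to zero at infinity are the translates of one radial function $Q$.
It is strictly decreasing in the radius, and it decays exponentially together with its gradient.
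\item[(iii)] The bounded solutions of $-\Delta\xi+\xi=(p-1)Q^{p-2}\xi$ are the functions $b\cdot\nabla Q$, $b\in\R^d$.
\end{enumerate}
\end{lemma}

The equation at the maximum gives $Q(0)\ge1$.
Equality would force $Q\equiv1$ by uniqueness for the radial initial value problem.
Hence
\begin{equation}\label{eq:Hessian}
 \nabla^2Q(0)=d^{-1}\bigl(Q(0)-Q(0)^{p-1}\bigr)I\quad\text{is invertible}.
\end{equation}

\subsection{Embedding and triangulation}
We use the following theorems of Nash~\cite{Nash}, Schm\"udgen~\cite{Schmudgen}, and Hardt and Hironaka~\cite{Hardt,Hironaka}, respectively.

\begin{theorem}\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item[(i)] Every smooth closed Riemannian $m$-manifold has a smooth isometric embedding in $\R^J$, where $J=m(3m+11)/2$.
\item[(ii)] A polynomial that is strictly positive on a compact real algebraic set agrees on that set with a sum of squares of polynomials.
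\item[(iii)] Every compact subanalytic subset of a Euclidean space is a compact polyhedron.
This applies to the image of a compact real analytic set under a polynomial map.
\end{enumerate}
\end{theorem}

\subsection{An averaging lemma}
The group in the next lemma is not required to act by isometries.

\begin{lemma}\label{lem:average}
Assume $R_g>0$.
Let a compact Lie group $K$ act smoothly on $M$, preserving $\mathrm dv_g$, and suppose that $L_g$ maps $K$-invariant functions to $K$-invariant functions.
Write $\bar v$ for the average of $v$ over $K$.
If
\begin{equation}\label{eq:gap}
 E_g(v)>2(p-1)Y\|v\|_p^2\qquad\text{for all smooth }v\ne0\text{ with }\bar v=0,
\end{equation}
then every solution of \eqref{eq:PDE} is $K$-invariant.
\end{lemma}
\begin{proof}
Let $u$ solve \eqref{eq:PDE}, and put $v=u-\bar u$.
The function $v$ is orthogonal in $L^2$ to every invariant function, in particular to $L_g\bar u$ and $\bar u^{p-1}$.
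Therefore
\[
 E_g(v)=\int_MvL_gu=Y\int_M(u^{p-1}-\bar u^{p-1})v
 \le(p-1)Y\int_M\max\{u,\bar u\}^{p-2}v^2.
\]
Since $\|\bar u\|_p\le\|u\|_p=1$, H\"older's inequality bounds the last integral by $2\|v\|_p^2$.
By \eqref{eq:gap}, $v=0$.
\end{proof}

\section{Non-isometric minimizers in every dimension}\label{sec:continuum}
We construct a metric for which the equation for functions of one coordinate $t$ is translation invariant, although the geometry of the slices varies with $t$.

\subsection{The metric}
Use the height $x\in[-1,1]$ and the longitude $\varphi$ on $S^2$.
On $(\R/L\mathbb Z)\times S^2$, consider
\begin{equation}\label{eq:threemetric}
 g_3=\mathrm dt^2+\frac{\mathrm dx^2}{w}+w\,(\mathrm d\varphi+\omega\dd t)^2,
\end{equation}
where $w$ and $\omega$ are smooth functions of $(t,x)$.
This is a smooth metric if $w>0$ for $|x|<1$, $w(t,\pm1)=0$, and $w_x(t,\pm1)=\mp2$.
Its volume form is $\mathrm dt\dd x\dd\varphi$, and
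\begin{equation}\label{eq:harmonic}
 |\mathrm dt|=1,\qquad\Delta t=0.
\end{equation}
The slices $\{t=\mathrm{const}\}$ are thus minimal and equidistant.
Their scalar curvature is $-w_{xx}$.
In the orthonormal frame $\sqrt w\,\partial_x$, $\partial_\varphi/\sqrt w$, their second fundamental form has diagonal entries $\mp w_t/(2w)$ and off-diagonal entries $-w\omega_x/2$.
The Gauss and Riccati equations give
\begin{equation}\label{eq:threescalar}
 R_{g_3}=-w_{xx}-\frac{w_t^2}{2w^2}-\frac{w^2\omega_x^2}{2}.
\end{equation}

Fix an even $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$ and $\int\beta^2=1$.
For $0\le\kappa\le1$, let $w_\kappa$ solve
\[
 -w_\kappa''=\kappa+(4-2\kappa)\beta^2,\qquad w_\kappa(\pm1)=0.
\]
It is even and concave, it is positive on $(-1,1)$, and $w_\kappa'(\pm1)=\mp2$.
Fix nonzero functions $\zeta\in C_c^\infty(\{\beta>0\})$ and $\tau\in C_c^\infty(0,1)$.
For $\kappa>0$, put
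\[
 L:=4\pi\sqrt{(N-1)/\kappa},\qquad w(t,x):=w_\kappa(x)+\eta\tau(t)\zeta(x),
\]
where $\tau$ is extended with period $L$.
We choose $\eta>0$ so small, independently of $\kappa$, that $w$ and
\[
 B:=2(-w_{xx}-\kappa)-w_t^2/w^2
\]
are bounded below by a positive constant for $x\in\operatorname{supp}\zeta$.
For the other values of $x$, we have $B=2(4-2\kappa)\beta^2$.
Hence $\sqrt B$ is smooth and vanishes near $x=\pm1$.
Set
\[
 \omega(t,x):=\int_0^x\frac{\sqrt{B(t,x')}}{w(t,x')}\dd x'.
\]
By \eqref{eq:threescalar}, $R_{g_3}=\kappa$.
Let $g$ be the product of $g_3$ with a fixed flat metric on $T^{N-3}$, so that $R_g=\kappa$.

\subsection{The minimizers and their isometry classes}
\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
Let $K=SO(3)\times T^{N-3}$ act on the slices in the standard way.
It preserves $\mathrm dv_g$, and its invariant functions are the functions of $t$.
By \eqref{eq:harmonic}, $L_g$ acts on them as $-\partial_t^2+c_N\kappa$.

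The metrics $g$ are bi-Lipschitz to the standard product metrics, uniformly in $\kappa$.
Inequality \eqref{eq:Sobolev} and the Poincar\'e inequality on each slice therefore give $\|v\|_p^2\le CE_g(v)$ when $\bar v=0$, with $C$ independent of $\kappa$.
The constant test function gives
\[
 Y\le c_N\kappa\operatorname{Vol}(g)^{2/N}=O(\kappa^{1-1/N}).
\]
Fix $\kappa$ so small that \eqref{eq:gap} holds.
By Lemma~\ref{lem:average}, every element of $\Y$ is a function of $t$.

Constants do not minimize.
Indeed, the second variation in the direction $\cos(2\pi t/L)$ is a positive multiple of
\[
 (2\pi/L)^2-(p-2)c_N\kappa=\frac{\kappa}{4(N-1)}-\frac{\kappa}{N-1}<0.
\]
Thus $\Y$ contains a nonconstant function $U(t)$, and with it all the translates $U_c(t)=U(t-c)$.

Let $\Psi$ be a conformal diffeomorphism, with $\Psi^*g=\vartheta^{4/(N-2)}g$.
Each function $\vartheta\cdot(U_c\circ\Psi)$ belongs to $\Y$ and so depends only on $t$.
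Hence all the ratios $U_c/U_{c'}$ are constant on the image of a slice.
If this image projected onto a nondegenerate interval of values of $t$, then $(\log U)'$ would be constant.
This is impossible for a nonconstant periodic function.
The same reasoning applies to $\Psi^{-1}$, so $\Psi$ permutes the slices, and $\vartheta$ is constant on each of them.
All slices have the same volume, whence $\vartheta=1$.
By \eqref{eq:harmonic}, $t\circ\Psi=\pm t+a$ for a constant $a$.

The isometry $\Psi$ preserves the integral over a slice of its squared scalar curvature.
Up to a constant factor, this integral is
\[
 t\mapsto\int_{-1}^1\bigl(w_\kappa''+\eta\tau(t)\zeta''\bigr)^2\dd x.
\]
It is a nonconstant continuous function on the circle, so only finitely many maps $t\mapsto\pm t+a$ preserve it.
Each isometry class therefore contains only finitely many of the $U_c$.
Since $U$ has a continuum of distinct translates, the theorem follows.
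\end{proof}

\section{The model problem on the sphere of matrices}\label{sec:model}
In this section,
\[
 k\ge3,\qquad m:=k^2-1,\qquad d:=k(k-1),\qquad 2<p<\frac{2m}{m-2}.
\]
Lemma~\ref{lem:ground} applies in both dimensions $m$ and $d$.
Let $S$ be the unit sphere in the space of real $k\times k$ matrices, with its round metric $\gamma_0$.
The group $O(k)$ acts on $S$ by left multiplication, and $\Gamma:=SO(k)$ acts by right multiplication.
For a symmetric matrix $A$ and a unit vector $z$, put
\[
 f_A(X):=\tr(AXX^\tp),\qquad f_z(X):=f_{zz^\tp}(X)=|X^\tp z|^2.
\]
These functions are $\Gamma$-invariant.
For $\lambda>0$, define
\begin{equation}\label{eq:model}
 \mu:=\inf\left\{\int_S\bigl(|\nabla u|^2+\lambda u^2\bigr):\ u\in H^1(S)\text{ is $\Gamma$-invariant},\ \|u\|_p=1\right\}.
\end{equation}

\begin{proposition}[Minimizers of the model]\label{prop:model}
For all sufficiently large $\lambda$, there is a nonconstant function $U:[0,1]\to(0,\infty)$ such that the positive minimizers of \eqref{eq:model} are exactly the functions
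\[
 U_z:=U\circ f_z\in C^\infty(S),\qquad z\in\RP^{k-1}.
\]
\end{proposition}

The proof has two steps.
We first show that low-energy invariant solutions concentrate along one orbit of rank-one matrices.
We then compare a minimizer with a solution depending only on the distance to that orbit.

\subsection{Concentration along an orbit}
For $x\in S^{k-1}$ and $W\in\R^{(k-1)\times k}=\R^d$ with $|W|<1$, put
\[
 X(x,W):=\begin{pmatrix}\sqrt{1-|W|^2}\,x^\tp\\ W\end{pmatrix}.
\]
These are tubular coordinates around the orbit of $e_1e_1^\tp$, and $f_{e_1}=1-|W|^2$.
An element $A\in\Gamma$ acts by $(x,W)\mapsto(A^\tp x,WA)$.
For every integrable $\Gamma$-invariant function $F$,
\begin{equation}\label{eq:slice}
 \int_SF=|S^{k-1}|\int_{|W|<1}F(X(e_1,W))\,(1-|W|^2)^{(k-2)/2}\dd W.
\end{equation}

Put $\varepsilon=\lambda^{-1/2}$.
Since $p$ is subcritical, \eqref{eq:model} has a nonnegative minimizer.
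So does its restriction to the functions of $f_{e_1}$, which are the invariants of the group $O(k)\times O(d)$ acting separately on the first row and on $W$.
In both cases, averaging test functions over the group shows that a minimizer solves the unrestricted Euler--Lagrange equation.
It is therefore smooth and positive, and a multiple $u_\varepsilon$ of it satisfies
\begin{equation}\label{eq:singular}
 -\varepsilon^2\Delta u_\varepsilon+u_\varepsilon=u_\varepsilon^{p-1}\qquad\text{on }S.
\end{equation}
For a solution of \eqref{eq:singular}, the quotient $\int_S(\varepsilon^2|\nabla u|^2+u^2)/\|u\|_p^2$ equals $(\int_Su^p)^{1-2/p}$.
A radial cutoff of $Q(W/\varepsilon)$ is admissible in both problems.
By \eqref{eq:slice}, both kinds of minimizers satisfy
\begin{equation}\label{eq:energy}
 \limsup_{\varepsilon\to0}\ \varepsilon^{-d}\int_Su_\varepsilon^p\le|S^{k-1}|\int_{\R^d}Q^p.
\end{equation}

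Let $s_1(X)\ge s_2(X)\ge\cdots$ be the singular values of $X$.
The distance from $X$ to the rank-one matrices in $S$ is at most $Cs_2(X)$.

\begin{lemma}\label{lem:concentration}
Let $\varepsilon\to0$ along a sequence, and let $u_\varepsilon$ be positive $\Gamma$-invariant solutions of \eqref{eq:singular} satisfying \eqref{eq:energy}.
\begin{enumerate}
\item[(i)] We have $1\le\max u_\varepsilon\le C$, and $s_2\le C\varepsilon$ at every maximum point.
\item[(ii)] Suppose that $\liminf u_\varepsilon(e_1e_1^\tp)>0$.
Along a subsequence,
\[
 v_\varepsilon(y):=u_\varepsilon(X(e_1,\varepsilon y))\rightarrow Q(y-y_0)\qquad\text{in }C^2_{\rm loc}(\R^d),
\]
where all columns of $y_0$ except possibly the first are zero.
For every $\delta>0$, there is $R$ such that $u_\varepsilon<\delta$ on $\{|W|\ge R\varepsilon\}$ for all small $\varepsilon$ in the subsequence.
\end{enumerate}
\end{lemma}
\begin{proof}
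The equation at a maximum point gives $\max u_\varepsilon\ge1$.
If the maxima were unbounded, rescaling at a maximum point would produce a positive solution of $-\Delta v=v^{p-1}$ on $\R^m$, contrary to Lemma~\ref{lem:ground}(i).
Thus $u_\varepsilon\le C$, and elliptic estimates give $|\nabla u_\varepsilon|\le C/\varepsilon$.

Suppose that $u_\varepsilon(X)\ge\delta$.
After a left multiplication, the rows of $X$ are orthogonal with lengths $s_1,s_2,\ldots$, and $s_1\ge k^{-1/2}$.
Since $k\ge3$, the first two rows of the matrices in the $\Gamma$-orbit of $X$ run through all pairs $(s_1a,s_2b)$ with $a,b$ orthonormal.
Choosing first $a$ and then $b$, we find at least $c\,\varepsilon^{1-k}(1+s_2/\varepsilon)^{k-2}$ points of the orbit at mutual distances at least $\varepsilon$.
On a ball of radius $c_\delta\varepsilon\le\varepsilon/2$ about each of them, $u_\varepsilon\ge\delta/2$.
If $\mathcal N$ is the $\varepsilon$-neighborhood of the orbit, the identity $m+1-k=d$ gives
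\begin{equation}\label{eq:orbit}
 \varepsilon^{-d}\int_{\mathcal N}u_\varepsilon^p\ge c_\delta'\bigl(1+s_2(X)/\varepsilon\bigr)^{k-2}.
\end{equation}
Together with \eqref{eq:energy}, this proves (i).

For (ii), dilate the coordinates $(x,W)$ by $1/\varepsilon$ about $(e_1,0)$.
A subsequence converges in $C^2_{\rm loc}$ to a positive solution of $-\Delta v+v=v^{p-1}$ on $\R^{k-1}\times\R^d$.
Invariance gives $u_\varepsilon(X(x,W))=u_\varepsilon(X(e_1,WA_x))$ with $A_x=I+O(|x-e_1|)$.
When $x-e_1$ and $W$ are $O(\varepsilon)$, we have $WA_x-W=O(\varepsilon^2)$.
The limit is therefore independent of the variable in $\R^{k-1}$.

By \eqref{eq:slice}, \eqref{eq:energy}, and Fatou's lemma, $v\in L^p(\R^d)$.
As $v$ is Lipschitz, it tends to zero at infinity.
Lemma~\ref{lem:ground}(ii) gives $v=Q(\cdot-y_0)$.
The stabilizer $SO(k-1)$ of $e_1$ preserves $v$ and hence fixes $y_0$.
It acts on the last $k-1\ge2$ columns with no nonzero fixed vector, so these columns of $y_0$ vanish.

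Finally, the convergence and \eqref{eq:energy} imply
\[
 \limsup_{\varepsilon\to0}\ \varepsilon^{-d}\int_{\{|W|\ge(R-1)\varepsilon\}}u_\varepsilon^p
 \le|S^{k-1}|\int_{|y|\ge R-1}Q(y-y_0)^p\dd y.
\]
Choose $R$ so that the right-hand side is less than $c_\delta'$.
The function $|W|$ is $\Gamma$-invariant and $1$-Lipschitz on $S$.
Thus \eqref{eq:orbit} excludes a point with $|W|\ge R\varepsilon$ and $u_\varepsilon\ge\delta$.
\end{proof}

\subsection{Identification of the minimizers}
\begin{proof}[Proof of Proposition~\ref{prop:model}]
For each $\varepsilon$, fix a positive minimizer $\tilde u_\varepsilon$ among the functions of $f_{e_1}$, normalized by \eqref{eq:singular}.
Let $r$ be the value of $|W|$ at one of its maximum points.
Replacing $W$ by a matrix with two orthogonal rows of length $r/\sqrt2$, and all other rows zero, gives another maximum point.
There $s_2\ge r/\sqrt2$, so $r\le C\varepsilon$ by Lemma~\ref{lem:concentration}(i).
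The Harnack inequality now gives the hypothesis of Lemma~\ref{lem:concentration}(ii).
The profiles $\tilde v_\varepsilon$ are radial.
Hence $\tilde v_\varepsilon\to Q$ and $\nabla\tilde v_\varepsilon(0)=0$.
In particular, $\tilde u_\varepsilon$ is nonconstant for small $\varepsilon$.

We claim that, for small $\varepsilon$, every positive minimizer $u_\varepsilon$ of \eqref{eq:model}, normalized by \eqref{eq:singular}, is a left translate of $\tilde u_\varepsilon$.
Suppose that this fails along a sequence $\varepsilon\to0$.
After a left translation, the restriction of $u_\varepsilon$ to the rank-one matrices attains its maximum at $e_1e_1^\tp$.
This maximum is bounded away from zero by Lemma~\ref{lem:concentration}(i) and the Harnack inequality, so Lemma~\ref{lem:concentration}(ii) applies.

If only the first column of $W$ is nonzero, then $X(e_1,W)$ has rank one.
Thus $v_\varepsilon$, restricted to these directions, has its maximum at the origin.
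It follows that $y_0=0$ and that the derivatives of $v_\varepsilon$ at the origin vanish in these directions.
The remaining derivatives vanish by $SO(k-1)$-invariance.
Consequently,
\begin{equation}\label{eq:centered}
 v_\varepsilon\rightarrow Q,\qquad\tilde v_\varepsilon\rightarrow Q,\qquad\nabla v_\varepsilon(0)=\nabla\tilde v_\varepsilon(0)=0.
\end{equation}

The $\Gamma$-invariant function $\xi_\varepsilon:=(u_\varepsilon-\tilde u_\varepsilon)/\|u_\varepsilon-\tilde u_\varepsilon\|_\infty$ satisfies
\[
 -\varepsilon^2\Delta\xi_\varepsilon+\xi_\varepsilon=q_\varepsilon\xi_\varepsilon,\qquad
 q_\varepsilon:=(p-1)\int_0^1\bigl(su_\varepsilon+(1-s)\tilde u_\varepsilon\bigr)^{p-2}\dd s.
\]
At a point where $|\xi_\varepsilon|=1$, the equation gives $q_\varepsilon\ge1$.
By the last assertion of Lemma~\ref{lem:concentration}, such a point satisfies $|W|\le R\varepsilon$ with $R$ fixed.
By invariance, we may take $x=e_1$ there.

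Rescale as in the proof of that lemma.
A subsequence of $\xi_\varepsilon$ converges in $C^1_{\rm loc}$ to a nonzero bounded solution of
\[
 -\Delta\xi+\xi=(p-1)Q^{p-2}\xi\qquad\text{on }\R^d.
\]
Lemma~\ref{lem:ground}(iii) gives $\xi=b\cdot\nabla Q$.
By \eqref{eq:centered}, $\nabla^2Q(0)b=\nabla\xi(0)=0$.
Then \eqref{eq:Hessian} gives $b=0$, a contradiction.

This proves the claim.
The set of minimizers is nonempty and invariant under left translations, so all left translates of $\tilde u_\varepsilon$ are minimizers.
Normalizing them in $L^p$ gives the functions $U_z$.
\end{proof}

\subsection{Differentials and distances}
The gradient of $f_A$ on $S$ is $2(A-f_A(X)I)X$.
Let $S^\circ$ be the open dense set of invertible matrices in $S$.
Then
\begin{equation}\label{eq:independence}
 X\in S^\circ,\quad\nabla f_A(X)=0\qquad\Longrightarrow\qquad A\in\R I.
\end{equation}
On $S^\circ$, we have $0<f_z<1$.
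The profile $U$ is smooth on $(0,1)$, because these are regular values of $f_z$.

\begin{lemma}\label{lem:distance}
The map $z\mapsto U_z$ is a continuous injection of $\RP^{k-1}$ into $C^\infty(S)$.
The quantity
\[
 D(z,z'):=\int_S\bigl(U_z^{p/2}-U_{z'}^{p/2}\bigr)^2
\]
depends only on the distance $\theta$ between $z$ and $z'$.
There is $\theta_0\in(0,1)$ such that it is strictly increasing for $0\le\theta\le\theta_0$.
\end{lemma}
\begin{proof}
Continuity and the dependence on $\theta$ alone follow from equivariance under $O(k)$.
Suppose that $U_z=U_{z'}$, and choose $X\in S^\circ$ with $a:=U'(f_z(X))\ne0$.
Put $a':=U'(f_{z'}(X))$.
By \eqref{eq:independence}, the matrix $azz^\tp-a'z'(z')^\tp$ is a multiple of $I$.
Its rank is at most $2<k$, so it is zero and $z'=\pm z$.

For $z(\theta)=\cos\theta\,e_1+\sin\theta\,e_2$, we have
\[
 \partial_\theta U_{z(\theta)}\big|_{\theta=0}=2U'(f_{e_1})\,e_1^\tp XX^\tp e_2\not\equiv0.
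\]
The smooth function $\theta\mapsto D(e_1,z(\theta))$ therefore has zero first derivative and positive second derivative at $\theta=0$.
\end{proof}

\section{Realization of intersections of quadrics}\label{sec:realization}
We now pass from the model to the Yamabe problem.
Let $k\ge3$ and $m=k^2-1$, let $G\subset O(k)$ be a finite group, and fix
\begin{equation}\label{eq:dimension}
 N\ge m+3+|G|\,m(3m+11).
\end{equation}
The exponent $p=2N/(N-2)$ is admissible in Section~\ref{sec:model}.
Fix $\lambda$, $\mu$, $U$, and $\theta_0$ as in Proposition~\ref{prop:model} and Lemma~\ref{lem:distance}.
They depend only on $k$ and $N$, and are chosen before the set $Z$ below.

\begin{theorem}[Prescribed minimizers]\label{thm:realization}
Let $Z\subset\RP^{k-1}$ be a nonempty $G$-invariant set which is the common zero set of a family of trace-free quadratic forms.
There are a smooth metric $g$ on $M=S^m\times S^2\times T^{N-m-2}$ and a homeomorphism $Z\to\Y(M,[g])$ with the following properties.
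\begin{enumerate}
\item[(i)] The action of each element of $G$ on $Z$ is induced by an isometry of $g$.
\item[(ii)] If $\operatorname{diam}Z\le\theta_0$, every conformal diffeomorphism acts on $Z$ by a distance-preserving bijection.
\end{enumerate}
\end{theorem}

Write $\ell:=N-m-2$ and $F:=S^2\times T^\ell$, with its standard product metric.
In this section, integrals and norms on $M=S\times F$ refer to the product $\mathrm d\nu$ of $\mathrm dv_{\gamma_0}$ and the invariant probability measure on $F$.
The group $K:=\Gamma\times SO(3)\times T^\ell$ preserves $\mathrm d\nu$.
Its invariant functions are the $\Gamma$-invariant functions on $S$.

\subsection{The metric on the base}
\begin{lemma}[The selecting tensor]\label{lem:selection}
There is a smooth nonnegative symmetric bilinear form $h$ on $T^*S$, invariant under $G$ and $\Gamma$, such that
\[
 h(\mathrm dU_z,\mathrm dU_z)\equiv0\qquad\Longleftrightarrow\qquad z\in Z.
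\]
\end{lemma}
\begin{proof}
Let $V$ be the span of $I$ and the matrices $zz^\tp$ with $z\in Z$.
The trace-free symmetric matrices defining $Z$ are orthogonal to $V$.
Hence $zz^\tp\in V$ if and only if $z\in Z$.

By \eqref{eq:independence}, the spaces $\{\nabla f_A(X):A\in V\}$ form a smooth subbundle of $TS^\circ$ of rank $\dim V-1$.
Let $\Pi$ be the orthogonal projection onto its orthogonal complement.
It is invariant under $G$ and $\Gamma$.
Applying \eqref{eq:independence} to $zz^\tp-A$, we obtain, for each $X\in S^\circ$,
\[
 \Pi\nabla f_z(X)=0\qquad\Longleftrightarrow\qquad z\in Z.
\]
Choose $X_*\in S^\circ$ with $U'(f_{e_1}(X_*))\ne0$.
Let $\chi\ge0$ be a smooth function of $(\det X)^2$ that is positive at $X_*$ and vanishes near $\{\det X=0\}$.
Set
\[
 h(\mathrm du,\mathrm du):=\chi\,|\Pi\nabla u|^2.
\]
This vanishes for $u=U_z$ when $z\in Z$.
If $z\notin Z$, write $z=\sigma e_1$ with $\sigma\in O(k)$; then $h(\mathrm dU_z,\mathrm dU_z)>0$ at $\sigma X_*$.
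\end{proof}

Let $\mathsf X_1,\ldots,\mathsf X_r$ be the vector fields on $S$ generated by an orthonormal basis of the Lie algebra of $\Gamma$, for a bi-invariant metric.
The tensor $\sum_j\mathsf X_j\otimes\mathsf X_j$ is invariant under $\Gamma$ and under left multiplication.
For $T\ge1$, put
\[
 E_T(v):=\int_M\Bigl(|\nabla_Sv|^2+T\sum_j|\mathsf X_jv|^2+T|\nabla_Fv|^2\Bigr)\dd\nu.
\]

\begin{lemma}\label{lem:coercivity}
If the $K$-average of $v$ is zero, then $\|v\|_p^2\le CT^{-(N-m)/N}E_T(v)$, with $C$ independent of $T$.
\end{lemma}
\begin{proof}
For each $X\in S$, apply the Poincar\'e inequality on the connected manifold $\Gamma\times F$ to $(A,y)\mapsto v(XA,y)$.
Integration in $X$ gives $T\|v\|_2^2\le CE_T(v)$.

The products $(S,T\gamma_0)\times F$ have uniformly bounded geometry for $T\ge1$.
On them, \eqref{eq:Sobolev} reads
\[
 T^{m/p}\|v\|_p^2\le CT^{m/2-1}\int_M\bigl(|\nabla_Sv|^2+T|\nabla_Fv|^2+Tv^2\bigr)\dd\nu.
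\]
The last integral is at most $CE_T(v)$, and $m/2-m/p-1=-(N-m)/N$.
\end{proof}

We can therefore fix $T$ such that
\begin{equation}\label{eq:choiceT}
 E_T(v)>2(p-1)\mu\|v\|_p^2\qquad\text{whenever }v\ne0\text{ and }\bar v=0.
\end{equation}
Define a metric $\gamma$ and a function $\psi$ on $S$ by
\begin{equation}\label{eq:base}
 \gamma^{-1}:=\gamma_0^{-1}+T\sum_j\mathsf X_j\otimes\mathsf X_j+h,\qquad
 e^\psi\dd v_\gamma=\mathrm dv_{\gamma_0}.
\end{equation}
Both are invariant under $G$ and $\Gamma$.

\subsection{Correction of the volume form and the scalar curvature}
\begin{lemma}\label{lem:metric}
There are constants $\alpha,\delta>0$ and smooth functions $\psi_1,\ldots,\psi_\ell$ on $S$ such that
\begin{equation}\label{eq:metric}
 g:=\gamma+\alpha^2g_{S^2}+\delta^2\sum_{j=1}^\ell e^{2\psi_j}\dd t_j^2
\end{equation}
has the following properties.
Its volume form is a constant multiple of $\mathrm d\nu$, and $c_NR_g=\lambda$.
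Moreover, $\alpha^{-2}\ge T$ and $\delta^{-2}e^{-2\psi_j}\ge T$ for all $j$.
Each element of $G$ lifts from $S$ to an isometry of $g$.
\end{lemma}
\begin{proof}
The volume condition holds if $\sum_j\psi_j=\psi$.
In that case, the formula for a multiply warped product gives
\begin{equation}\label{eq:scalar}
 R_g=R_\gamma+\frac2{\alpha^2}-2\Delta_\gamma\psi-|\nabla\psi|_\gamma^2-\sum_j|\nabla\psi_j|_\gamma^2.
\end{equation}
Choose $\alpha$ so small that $\alpha^{-2}\ge T$ and the $G$-invariant function
\[
 b:=R_\gamma+\frac2{\alpha^2}-2\Delta_\gamma\psi-2|\nabla\psi|_\gamma^2-\frac\lambda{c_N}
\]
is positive.
By Theorem~\ref{thm:quoted}(i), the metric $b\gamma/(2m|G|)$ is induced by a smooth map $(\phi_1,\ldots,\phi_J):S\to\R^J$, where $J=m(3m+11)/2$.
Taking the trace with respect to $\gamma$ gives
\[
 \sum_{i=1}^J|\nabla\phi_i|_\gamma^2=\frac b{2|G|}.
\]

Let the list $\psi_1,\ldots,\psi_\ell$ consist of $\psi$, the $2|G|J$ functions $\pm\phi_i\circ\sigma$ with $\sigma\in G$, and zeros.
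There are enough entries by \eqref{eq:dimension}.
Then
\[
 \sum_j\psi_j=\psi,\qquad\sum_j|\nabla\psi_j|_\gamma^2=|\nabla\psi|_\gamma^2+b,
\]
and \eqref{eq:scalar} gives $c_NR_g=\lambda$.
This holds for every $\delta$, so we may choose $\delta$ with $\delta^{-2}e^{-2\psi_j}\ge T$.

Composition with an element of $G$ permutes the list $(\psi_j)$.
Combining its action on $S$ with the corresponding permutation of the circles gives an isometry of \eqref{eq:metric}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Let $g$ be the metric of Lemma~\ref{lem:metric}.
Replacing $\mathrm dv_g$ by $\mathrm d\nu$ multiplies all Yamabe quotients by one constant.
It changes neither condition \eqref{eq:gap} nor, apart from normalization, the minimizers.
We make this replacement in $E_g$ and $Y$.

For a $K$-invariant function $u$, equation \eqref{eq:base} gives
\begin{equation}\label{eq:reduced}
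 E_g(u)=\int_S\bigl(|\nabla u|_{\gamma_0}^2+\lambda u^2\bigr)+\int_Sh(\mathrm du,\mathrm du).
\end{equation}
Testing with $U_z$ for some $z\in Z$ gives $Y\le\mu$.
For every $v$, we have $E_g(v)\ge E_T(v)$, so \eqref{eq:choiceT} implies \eqref{eq:gap}.
On functions of $X$ alone, $L_gu=-\operatorname{div}_{\gamma_0}(\gamma^{-1}\mathrm du)+\lambda u$, and this operator commutes with $\Gamma$.
Lemma~\ref{lem:average} shows that every Yamabe minimizer is $K$-invariant.

By \eqref{eq:reduced}, $Y=\mu$.
A positive normalized invariant function attains this value exactly when it minimizes \eqref{eq:model} and $h(\mathrm du,\mathrm du)\equiv0$.
Proposition~\ref{prop:model} and Lemma~\ref{lem:selection} give
\[
 \Y(M,[g])=\{U_z:z\in Z\}.
\]
Since $Z$ is compact, Lemma~\ref{lem:distance} shows that $z\mapsto U_z$ is a homeomorphism onto $\Y$.

Assertion (i) follows from Lemma~\ref{lem:metric} and the identity $U_z(\sigma X)=U_{\sigma^{-1}z}(X)$.
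For (ii), let $g_z$ be the unit-volume Yamabe metric given by $U_z$.
Its volume form is $U_z^p\dd\nu$, so
\[
 D(z,z')=2-2\int_M\sqrt{\mathrm dv_{g_z}\dd v_{g_{z'}}}.
\]
The right-hand side is unchanged when both metrics are pulled back by the same diffeomorphism.
Thus the conformal group preserves $D$ on $Z\times Z$.
If $\operatorname{diam}Z\le\theta_0$, then $D$ determines the distance by Lemma~\ref{lem:distance}.
\end{proof}

\section{Moduli spaces and proof of the classification}\label{sec:proofs}
\subsection{The necessary condition}
We use the analytic Lyapunov--Schmidt reduction of \cite{CCR,ENS}, with one projection for the whole set of minimizers.

\begin{proposition}\label{prop:necessary}
For every closed connected $(M,g)$ of dimension at least three, $\Mod(M,[g])$ is a nonempty compact polyhedron.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:standard}, we may assume that $\Y$ and $H:=\Conf(M,[g])$ are compact.
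After averaging $g$, the group $H$ acts by isometries.
Choose
\[
 \Lambda>(p-1)|Y|\max_{u\in\Y}\|u\|_\infty^{p-2}.
\]
Let $P$ be the $L^2$ projection onto the span $\mathsf E$ of the eigenfunctions of $L_g$ with eigenvalue at most $\Lambda$.
It commutes with $H$.

Suppose that $u,u'\in\Y$ and $Pu=Pu'$.
For $v=u-u'$, equation \eqref{eq:PDE} gives
\[
 \Lambda\|v\|_2^2\le E_g(v)=Y\int_M\bigl(u^{p-1}-(u')^{p-1}\bigr)v.
\]
By the choice of $\Lambda$, this forces $v=0$.
Thus $P$ is an equivariant homeomorphism of $\Y$ onto a compact subset of $\mathsf E$.

Fix $u_0\in\Y$ and $0<a<1$.
The map $\mathcal F(u):=L_gu-Yu^{p-1}$ is real analytic from the positive functions in $C^{2,a}$ to $C^{0,a}$.
The operator $(I-P)D\mathcal F(u_0)$ has a positive definite quadratic form on $\ker P$.
It is Fredholm of index zero between the kernels of $P$ in the two H\"older spaces, and hence invertible.
By the analytic implicit function theorem, the solutions of $(I-P)\mathcal F(u)=0$ near $u_0$ are $u=\xi+\eta(\xi)$, with $\xi\in\mathsf E$ and $\eta$ analytic.
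Near $Pu_0$, the set $P\Y$ is therefore defined by the finitely many analytic equations
\[
 P\mathcal F(\xi+\eta(\xi))=0,\qquad\int_M(\xi+\eta(\xi))^p=1.
\]
So $P\Y$ is a compact real analytic set.

Finitely many $H$-invariant polynomials on $\mathsf E$ separate the orbits of the compact group $H$.
They map $P\Y/H$ homeomorphically onto a polynomial image of $P\Y$.
Theorem~\ref{thm:quoted}(iii) completes the proof.
\end{proof}

\subsection{Proofs of the realization results}
The trace condition in Theorem~\ref{thm:realization} costs only two coordinates.

\begin{lemma}\label{lem:tracefree}
Let $Z\subset\RP^s$ be the common zero set of quadratic forms $q_i$.
As a subset of $\RP^s\subset\RP^{s+2}$, it is the common zero set of trace-free quadratic forms.
\end{lemma}
\begin{proof}
Call the new coordinates $t_1,t_2$, and use $t_1t_2$, $t_1^2-t_2^2$, and $q_i-(\tr q_i)t_1^2$.
The first two forms vanish together only when $t_1=t_2=0$.
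\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:necessary}.
Conversely, let $\Delta$ be a nonempty finite simplicial complex.
After a barycentric subdivision, a set of vertices spans a simplex if and only if any two of them span an edge.
Number the vertices $1,\ldots,s$.
Put $k=s+3$, with coordinates $(z_0,z_1,\ldots,z_s,t_1,t_2)$ on $\R^k$, and let $G$ be the group of sign changes of $z_1,\ldots,z_s$.
Fix any $N$ satisfying \eqref{eq:dimension}, and then $\theta_0$ as in Section~\ref{sec:realization}.

Choose $\theta_0/2>a_1>\cdots>a_s>0$, and define
\[
 Z':=\Bigl\{y\in\R^s:\ \sum_i\frac{y_i^2}{a_i^2}=1,\quad y_iy_j=0\text{ if }i\ne j\text{ and }\{i,j\}\text{ is not an edge}\Bigr\}.
\]
The map $y\mapsto(y_i^2/a_i^2)_i$ induces a homeomorphism from $Z'/G$ onto the geometric realization $|\Delta|$.
Let
\[
 Z:=\{[1:y:0:0]:y\in Z'\}\subset\RP^{k-1}.
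\]
Inside $\RP^s$, it is the zero set of $\sum_{i\ge1}z_i^2/a_i^2-z_0^2$ and the products $z_iz_j$ indexed by non-edges.
It is $G$-invariant and has diameter at most $2a_1<\theta_0$.
By Lemma~\ref{lem:tracefree}, Theorem~\ref{thm:realization} applies.

It remains to show that every distance-preserving bijection $\tau$ of $Z$ is induced by an element of $G$.
Let $\widehat Z\subset\R^{s+1}$ be the set of unit representatives with $z_0>0$.
It spans $\R^{s+1}$, since $Z'$ contains all the points $\pm a_ie_i$.
The inner products between its elements are positive, so $\tau$ preserves them and extends to an orthogonal map of $\R^{s+1}$.

The point of the convex hull of $\widehat Z$ nearest to the origin is unique and nonzero.
It is fixed by $G$, and so it is a multiple of $e_0$.
It is also fixed by $\tau$.
Hence $\tau e_0=e_0$, and $\tau$ restricts to an orthogonal map of $\R^s$ preserving $Z'$.
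The points of $Z'$ of largest norm are $\pm a_1e_1$, so $\tau e_1=\pm e_1$.
The points of $Z'\cap e_1^\perp$ of largest norm are $\pm a_2e_2$, so $\tau e_2=\pm e_2$.
Continuing in this way gives $\tau\in G$.

By Theorem~\ref{thm:realization}(i) and (ii), the orbits of the conformal group on $Z$ are exactly the orbits of $G$.
Therefore $\Mod(M,[g])\cong Z/G\cong|\Delta|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Closed smooth manifolds have finite triangulations, and every finitely presented group is the fundamental group of a finite connected simplicial complex.
Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Choose $\rho$ with $|x|<\rho$ on $A$.
By Theorem~\ref{thm:quoted}(ii), there are polynomials $P_1,\ldots,P_r$ with $\rho^2-|x|^2=\sum_iP_i(x)^2$ on $A$.
The graph of $(P_1,\ldots,P_r)$ over $A$ is an algebraic subset of the sphere $\{|y|=\rho\}\subset\R^{s+r}$.
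Homogenize its equations, including $|y|^2=\rho^2y_0^2$.
The last equation excludes real points at infinity.
Thus $A$ is homeomorphic to the zero set in $\RP^{s+r}$ of finitely many homogeneous polynomials.
After multiplying each of them by all monomials of a suitable degree, we may assume that they have a common degree $e$.

The Veronese map of degree $e$ embeds $\RP^{s+r}$ onto the real zero set of a family of quadratic forms.
It turns the equations of $A$ into linear equations, which we square.
Hence $A$ is homeomorphic to an intersection of real quadrics.
Lemma~\ref{lem:tracefree} and Theorem~\ref{thm:realization}, with $G$ trivial, give the required metric in every dimension satisfying \eqref{eq:dimension}.
\end{proof}

\end{document}
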